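\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gk}{\mathfrak{k}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gu}{\mathfrak{u}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\bfi}{\mathbf{i}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
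\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Total positivity and real Schubert calculus in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B. and M. Shapiro conjectured that a Schubert problem on a Grassmannian has only real and transverse solutions when its flags form a totally positive tuple. We prove this for every minuscule flag variety $G/P$, including the Cayley plane and the Freudenthal variety. On the other cominuscule varieties, either all the solutions are real or none is, according to a count of short roots. We also prove reality and transversality for monotone problems, and for a class of Levi-movable problems on every $G/P$, type $E_8$ included. Transversality is proved by bending a positive tuple along unipotent subgroups. Reality is then deduced from an identity between logarithmic volume forms on Bott-Samelson cells.
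\end{abstract}
\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
Throughout, $G$ is a simply connected complex simple Lie group, considered with its split real form. The intersection of Schubert cells for two opposite flags was decomposed by Deodhar \cite{D}. Webster and Yakimov \cite{WY} extended this to the double flag variety, and Mouquin \cite{Mo} lifted the decompositions to Bott-Samelson varieties, with explicit coordinates on each piece. Coordinates of this kind are the ones in which Lusztig's total positivity \cite{Lu} is expressed. With three or more flags there is no such parametrization: the points of a finite intersection of Schubert varieties are algebraic functions of the flags, and they need not be real when the flags are real. We show in this article that total positivity nevertheless controls these points, in every Lie type.

Much is known about reality on Grassmannians. Vakil \cite{V} showed that every Schubert problem has only real solutions for some choice of flags. Flags osculating a rational normal curve at real points always have this property. This is the Shapiro conjecture, proved by Eremenko and Gabrielov \cite{EG} for $2$-planes and by Mukhin, Tarasov and Varchenko \cite{MTV1, MTV2} in general. Purbhoo \cite{P} deduced from it the analogue for $OG(n,2n+1)$. For other flag varieties the naive analogue can fail \cite{S2}; see \cite{S3} for a survey.

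Osculating tuples have very few parameters. B. and M. Shapiro also conjectured that the conclusion holds on the whole open set of totally positive tuples \cite[Conjecture 4.1]{S1}. The secant conjecture \cite{GHH} is a special case, and the monotone and monotone secant conjectures \cite{RSSS, HHM} are versions for partial flag varieties of type $A$. The closest earlier results are those of Eremenko, Gabrielov, Shapiro and Vainshtein \cite{EGSV} in the setting of rational functions, of Arkani-Hamed, Lam and Spradlin \cite{ALS} on four lines in $\mathbb{P}^3$, and of Karp and Purbhoo \cite{KP}, who proved the divisor form of the secant conjecture following \cite{K}. These all concern type $A$. Our proof is uniform in the Lie type and does not use the theorem of Mukhin, Tarasov and Varchenko.

\subsection{Positive tuples and Schubert problems}
Fix opposite real Borel subgroups $B, B_-$ and let $N_-^{>0}$ be the totally positive part of the unipotent radical of $B_-$. By a \textit{flag} we mean a Borel subgroup $F$ of $G$. We write $N_F$ for its unipotent radical, and $g\cdot F$ for $gFg^{-1}$.

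\begin{defn}[\cite{FG}]
A tuple $\bfF=(F_1,\dots,F_m)$ of real flags, $m\geqslant 3$, is \textit{positive} if a real point of the adjoint group carries it to
\begin{equation}\label{normal}
(B,\; n_2\cdot B,\; n_2n_3\cdot B,\;\dots,\; n_2\cdots n_{m-1}\cdot B,\; B_-),\qquad n_j\in N_-^{>0}.
\end{equation}
\end{defn}

Let $P\supset B$ be a parabolic subgroup with unipotent radical $U$, and let $X=G/P$. Let $\triangle(\gu)$ be the set of roots of $\gu$, and $W^P$ the set of minimal length representatives for $W/W_P$. For $w\in W^P$ and $F=g\cdot B_-$, the Schubert cell $C_w(F)=gB_-wP/P$ has codimension $l(w)$ in $X$. We denote its closure by $X_w(F)$ and set
$$
\Phi(w)=\{\beta>0\mid w\beta<0\}\subset\triangle(\gu).
$$

\begin{defn}
A \textit{Schubert problem} on $X$ is a sequence $\bfw=(w_1,\dots,w_m)$ in $W^P$ such that $\sum_i l(w_i)=\dim X$ and the intersection number $c(\bfw)$ of the $X_{w_i}$ is nonzero. A \textit{solution} for $\bfF$ is a point of $\bigcap_iX_{w_i}(F_i)$. It is \textit{transverse} if the $X_{w_i}(F_i)$ are smooth and meet transversally there. We call $\bfw$ \textit{balanced} if the sets $\Phi(w_1),\dots,\Phi(w_m)$ contain together, with multiplicity, as many short roots as $\triangle(\gu)$.
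\end{defn}

In types $A$, $D$ and $E$ every problem is balanced.

\subsection{Cominuscule varieties and monotone problems}
Recall that a simple root $\theta$ is \textit{cominuscule} if the maximal parabolic subgroup $P_\theta$ has a commutative unipotent radical. Let $\theta_1,\dots,\theta_s$ be distinct cominuscule simple roots. In type $A$ we list them in their order along the Dynkin diagram. In the other types one has $s\leqslant3$, and any order is allowed. Let $P=\bigcap_kP_{\theta_k}$. We call a Schubert problem on $G/P$ \textit{monotone} if there are indices $k_1\leqslant\dots\leqslant k_m$ such that $X_{w_i}$ is pulled back from $G/P_{\theta_{k_i}}$. In particular, every problem on a cominuscule variety $G/P_\theta$ is monotone.

\begin{thm}\label{mainA}
Let $\bfw$ be a monotone Schubert problem and $\bfF$ a positive tuple.

1) If $\bfw$ is balanced, it has exactly $c(\bfw)$ solutions for $\bfF$, and all of them are real and transverse.

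2) If $\bfw$ is not balanced, it has no real solution for $\bfF$.
\end{thm}

\begin{cor}\label{minuscule}
On a minuscule flag variety of any type, every Schubert problem has only real and transverse solutions for every positive tuple.
\end{cor}

For instance, $16$ Schubert divisors in positive position meet in $78$ distinct real points of the Cayley plane $E_6/P_1$, and $27$ of them meet in $13110$ distinct real points of the Freudenthal variety $E_7/P_7$. The same method bounds overdetermined intersections.

\begin{thm}\label{mainB}
Let $\bfF$ be a positive tuple and $\ga$ any commutative subalgebra of $\g(\IR)$. Then the subspaces $\ga\cap\gn_{F_i}$ are linearly independent. In particular, if $X$ is cominuscule and $\bigcap_iX_{w_i}(F_i)$ has a real point, then $\sum_il(w_i)\leqslant\dim X$.
\end{thm}

In type $A$ the last statement is the bound predicted by the Grassmann convexity conjecture of \cite{SS}, in its form for tuples of flags; see \cite{SSS, FTWZ}.

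\subsection{Arbitrary parabolic subgroups}
Let now $P$ be arbitrary. The \textit{level} of a root is the sum of its coefficients on the simple roots lying in $\triangle(\gu)$. A Schubert problem is \textit{Levi-movable} if, for each $j$, the sets $\Phi(w_i)$ contain together as many roots of level $j$ as $\triangle(\gu)$. By \cite[Theorem 15]{BK}, this is the notion introduced by Belkale and Kumar. We call $w\in W^P$ \textit{mild} if $-w^{-1}\alpha$ has level at most $1$ for every simple root $\alpha$.

\begin{thm}\label{mainC}
Let $\bfw$ be a balanced Levi-movable Schubert problem on $G/P$ in which all but at most two of the $w_i$ are mild. Then for every positive tuple, $\bfw$ has exactly $c(\bfw)$ solutions, and all of them are real and transverse.
\end{thm}

\begin{exa}
For a problem with three conditions, only one has to be mild. An element $w$ is mild whenever $\Phi(w)$ consists of roots of level $1$, though this is not necessary. On an adjoint variety of type $D$ or $E$, such as $E_8/P_8$, only the highest root has level greater than $1$. So Theorem \ref{mainC} covers all Levi-movable problems on these varieties.
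\end{exa}

We do not know whether the mildness hypothesis can be removed. We also make no claim about transversality at the non-real solutions of an unbalanced problem.

The proofs have two independent parts. In Section 3 we show that the number of real solutions does not depend on the positive tuple. In Section 4 we construct one positive tuple for which all solutions are real. The two are combined in Section 5.

\subsection{General notation}
Lie algebras of groups are written with gothic letters, and $e$ is the identity of any group. Indices in an $m$-tuple of flags are read modulo $m$. For a tuple of functions $t=(t_1,\dots,t_k)$ we write $dt=\bigwedge_jdt_j$ and $\dlog t=\bigwedge_j dt_j/t_j$. Equalities between top degree forms are always understood up to sign.

\section{Lie theory background}

We fix our conventions, and record one lemma on positive tuples and one on Schubert problems.

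\subsection{Notation}
Let $H=B\cap B_-$, and let $N$, $N_-$ be the unipotent radicals of $B$, $B_-$. Let $w_0$ be the longest element of the Weyl group $W$, and $\rho$ the half sum of the positive roots. Fix a real Chevalley basis of $\g$, with root vectors $e_\beta$, and put $x_\beta(z)=\exp(ze_\beta)$. For a simple root $\alpha$, let $\check\alpha:\IC^*\to H$ be the coroot and $\bar s_\alpha=x_\alpha(-1)x_{-\alpha}(1)x_\alpha(-1)$. Products along reduced words define representatives $\bar w$ of all $w\in W$. We fix an invariant symmetric form on $\g$. Its value on $(e_\beta,e_{-\beta})$ depends only on the length of $\beta$.

\subsection{Positive tuples}
Let $(\alpha_1,\dots,\alpha_d)$ be a reduced word for $w_0$. Then
\begin{equation}\label{lusztig}
N_-^{>0}=\{x_{-\alpha_1}(t_1)\cdots x_{-\alpha_d}(t_d)\mid t_k>0\}.
\end{equation}
We use the following facts.
\begin{itemize}
\item[(P1)] The set $N_-^{>0}$ is an open subsemigroup of $N_-(\IR)$, equal to the intersection of its closure with $Bw_0B$. It contains $\exp(zf)$ for $z>0$, where $f$ is the sum of the $e_{-\alpha}$ over the simple roots \cite[Sections 2, 4, 5]{Lu}.
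\item[(P2)] Cyclic shifts and reversal preserve positivity of tuples \cite[Theorem 1.2]{FG}. Hence subtuples of a positive tuple are positive, and any two of its flags are opposite.
\end{itemize}
For a simple root $\alpha$, let $\chi_\alpha:N_-\to\IC$ be the homomorphism with $\chi_\alpha(x_{-\beta}(t))=\delta_{\alpha\beta}t$ for simple $\beta$. On the element in (\ref{lusztig}), its value is the sum of the $t_k$ with $\alpha_k=\alpha$. This gives
\begin{itemize}
\item[(P3)] The $\chi_\alpha$ are positive on $N_-^{>0}$, and a subset of $N_-^{>0}$ on which they are all bounded is relatively compact in $N_-(\IR)$.
\end{itemize}

\begin{lem}\label{openclosed}
Let $\bfF(t)$ be a continuous family of tuples of real flags, with $t$ in an interval, such that $F_i(t)$ and $F_{i+1}(t)$ are opposite for all $i$ and $t$. If one tuple of the family is positive, then all are.
\end{lem}
\begin{proof}
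Real opposite pairs form a homogeneous space. So we may assume that $F_1(t)=B$ and $F_m(t)=B_-$ for all $t$, and that the set $J$ of those $t$ for which $\bfF(t)$ has the form (\ref{normal}) is non-empty. It is open by (P1).

Let $t\in J$ tend to $t_0$. The product $n_2(t)\cdots n_{m-1}(t)$ converges, because $F_{m-1}(t_0)$ is opposite to $B_-$. The $\chi_\alpha$ are additive, so by (P3) each $n_j(t)$ converges along a subsequence to some $n_j\in N_-(\IR)$. As $F_{j-1}(t_0)$ and $F_j(t_0)$ are opposite, one has $n_j\in Bw_0B$. Hence $n_j\in N_-^{>0}$ by (P1), and $J$ is closed.
\end{proof}

\subsection{Schubert problems}
For $y=gP\in X$ let $U_y=gUg^{-1}$. The invariant form identifies $T_y^*X$ with $\gu_y$. It identifies the conormal space at $y$ of the $F$-orbit through $y$ with $\gu_y\cap\gn_F$.

Let $\calF$ be the variety of flags. For a Schubert problem $\bfw$, let $I\subset X\times\calF^m$ be the variety of pairs $(y,\bfF)$ such that $y$ is a solution for $\bfF$. It is a homogeneous bundle over $X$ with irreducible fibers, so it is irreducible. By Kleiman's theorem \cite{Kl}, a general $\bfF$ has exactly $c(\bfw)$ solutions, and they are transverse and lie in the cells $C_{w_i}(F_i)$.

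\begin{lem}\label{exhaust}
If $\bfw$ has $c(\bfw)$ transverse solutions for $\bfF$, then it has no other solution for $\bfF$.
\end{lem}
\begin{proof}
The projection $I\to\calF^m$ is a local isomorphism at a transverse solution. So every tuple close to $\bfF$ has a solution close to each of the given ones. Suppose that $y$ is a further solution. Since $I$ is irreducible, $(y,\bfF)$ is a limit of points of $I$ lying over general tuples. These tuples would have more than $c(\bfw)$ solutions.
\end{proof}

\section{Bending a positive tuple}

A failure of transversality is a linear relation $\sum_i\xi_i=0$ with $\xi_i\in\gn_{F_i}$. We integrate it to a relation in $G$, which deforms the tuple without leaving the positive locus. We then show that no such deformation exists. In this section $N_i=N_{F_i}$.

\subsection{Unipotent relations}

\begin{pro}\label{bend}
Let $\bfF$ be positive. Let $u_i:\IR\to N_i(\IR)$ be polynomial maps with $u_i(0)=e$ and
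$$
u_1(t)u_2(t)\cdots u_m(t)=e,\qquad t\in\IR.
$$
Suppose that for all but at most two indices $i$, the image of $u_i(t)$ in the vector space $N_i/[N_i,N_i]$ is linear in $t$. Then $u_i(t)=e$ for all $i$ and $t$.
\end{pro}
\begin{proof}
Let $g_i(t)=u_1(t)\cdots u_i(t)$, so that $g_0=g_m=e$, and put
$$
F_i(t)=g_{i-1}(t)\cdot F_i=g_i(t)\cdot F_i.
$$
The pair $(F_i(t),F_{i+1}(t))=g_i(t)\cdot(F_i,F_{i+1})$ is opposite for every $i$ modulo $m$. By Lemma \ref{openclosed}, $\bfF(t)$ is positive for all $t\in\IR$. Applying $g_{i-1}(t)^{-1}$ to three consecutive flags, one sees that
$$
(F_{i-1},\;F_i,\;u_i(t)\cdot F_{i+1})
$$
is positive for all $t$.

Let $i$ be an index with the linearity property. By (P2) we may assume that $(F_{i-1},F_{i+1},F_i)=(B,n\cdot B,B_-)$ with $n\in N_-^{>0}$. Then $u_i(t)n$ lies in a conjugate of $N_-^{>0}$ by the real torus of the adjoint group. There are finitely many such conjugates, and no $\chi_\alpha$ vanishes on them. Thus $\chi_\alpha(u_i(t)n)$ is an affine function of $t$ without a real zero, so it is constant. By (P3), $u_i(t)n$ is bounded. A bounded polynomial map is constant, so $u_i(t)=e$.

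What remains is a relation $u_a(t)u_b(t)=e$ between the two exceptional indices. Since $F_a$ and $F_b$ are opposite, $N_a\cap N_b=\{e\}$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
If $\xi_i\in\ga\cap\gn_i$ and $\sum_i\xi_i=0$, then Proposition \ref{bend} applies to $u_i(t)=\exp(t\xi_i)$, so every $\xi_i$ is zero. For the second statement, let $y$ be the real point and take $\ga=\gu_y(\IR)$. The dimension of $\ga\cap\gn_i$ is the codimension of the $F_i$-orbit of $y$, which is at least $l(w_i)$.
\end{proof}

In Section 4 we will need the following property of a Schubert problem over $\IC$.

\begin{defn}
A Schubert problem is \textit{stiff} if, for a general point $(y,\bfF)\in I$, the only solution of $u_1\cdots u_m=e$ with $u_i\in U_y\cap N_i$ is $u_1=\dots=u_m=e$.
\end{defn}

\subsection{Monotone problems}
Let $\theta_1,\dots,\theta_s$ and $P$ be as in Section 1.3. Let $\ga_k\subset\gu$ be the Lie algebra of the unipotent radical of $P_{\theta_k}$, and for $y=gP$ put $\ga_k(y)=\Ad(g)\ga_k$.

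\begin{lem}\label{linear}
Let $\xi_k\in\ga_k$. Then $\xi_1+\dots+\xi_s=0$ if and only if $\exp\xi_1\cdots\exp\xi_s=e$.
\end{lem}
\begin{proof}
Sums and intersections of the $\ga_k$ are ideals of $\gb$ spanned by root spaces.

\noindent\textbf{Case $s\leqslant3$}: Either equation implies that $\xi_k\in\ga_k\cap\sum_{l\neq k}\ga_l$. Hence every $\xi_k$ lies in $\gc=\sum_{k\neq l}\ga_k\cap\ga_l$. Any two summands of $\gc$ lie in a common $\ga_k$, so $\gc$ is commutative. The two equations are therefore equivalent.

\noindent\textbf{Type $A$}: The support of a root is an interval, so
$$
(\ga_1+\dots+\ga_k)\cap(\ga_{k+1}+\dots+\ga_s)\subset\ga_{k+1}.
$$
Let $\eta_k=\xi_1+\dots+\xi_k$ and $\eta_k'=\log(\exp\xi_1\cdots\exp\xi_k)$. For $k<s$, the first equation implies $\eta_k\in\ga_{k+1}$, and the second implies $\eta_k'\in\ga_{k+1}$. In either case, if $\eta_k=\eta_k'$, then this element commutes with $\xi_{k+1}$, and so $\eta_{k+1}=\eta'_{k+1}$. By induction $\eta_s=\eta_s'$.
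\end{proof}

\begin{pro}\label{monotone}
Let $\bfw$ be monotone. Then $\bfw$ is stiff. If $\bfF$ is positive, then every real solution is transverse, and its image in $G/P_{\theta_{k_i}}$ lies in the cell of $w_i$ for each $i$.
\end{pro}
\begin{proof}
Let $y\in X$ and $\xi_i\in\ga_{k_i}(y)\cap\gn_i$. The indices with the same value of $k_i$ are consecutive, and the corresponding $\xi_i$ commute. So Lemma \ref{linear} gives
\begin{equation}\label{equiv}
\textstyle\sum_i\xi_i=0\quad\Longleftrightarrow\quad\exp\xi_1\cdots\exp\xi_m=e.
\end{equation}
At a general point of $I$, the spaces $\gu_y\cap\gn_i=\ga_{k_i}(y)\cap\gn_i$ are independent. Hence $\bfw$ is stiff.

Let now $\bfF$ be positive and $y$ a real solution. By (\ref{equiv}) and Proposition \ref{bend}, applied to $u_i(t)=\exp(t\xi_i)$, the subspaces $\ga_{k_i}(y)\cap\gn_i$ of $\gu_y$ are independent. The $i$-th one is the conormal space of the cell of $G/P_{\theta_{k_i}}$ containing the image of $y$, so its dimension is at least $l(w_i)$. Since $\sum_il(w_i)=\dim\gu_y$, equality holds for all $i$. Thus $y$ lies over the cell of $w_i$, the variety $X_{w_i}(F_i)$ is smooth at $y$ with conormal space $\ga_{k_i}(y)\cap\gn_i$, and $y$ is transverse.
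\end{proof}

\subsection{Levi-movable problems}
Let $P$ be arbitrary. Let $\gu^j$ be the sum of the root spaces of level at least $j\geqslant1$, and $\gu^j_y=\Ad(g)\gu^j$ for $y=gP$. One has $[\gu_y^j,\gu_y^k]\subset\gu_y^{j+k}$. The next lemma is stated so that it applies also to limits of conormal spaces. All spaces in it are real.

\begin{lem}\label{graded}
Let $\bfF$ be positive and $y\in X(\IR)$. For each $i$ let $\gm_i^1\supset\gm_i^2\supset\cdots$ be subspaces such that
\begin{itemize}
\item[a)] $\gm_i^j\subset\gu_y^j\cap\gn_i$ and $[\gm_i^j,\gm_i^k]\subset\gm_i^{j+k}$ for all $j,k$;
\item[b)] $\sum_i\dim\gm_i^j=\dim\gu_y^j$ for all $j$;
\item[c)] $\gm_i^2\subset[\gn_i,\gn_i]$ for all but at most two $i$.
\end{itemize}
Then $\gu_y=\bigoplus_i\gm_i^1$, and $\gm_i^1=\gu_y\cap\gn_i$ for all $i$.
\end{lem}
\begin{proof}
Let $M_i^j=\exp\gm_i^j$ and $U_y^j=\exp\gu_y^j$, and consider the sum maps
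$$
\sigma_j:\;\bigoplus_i\gm_i^j/\gm_i^{j+1}\longrightarrow\gu_y^j/\gu_y^{j+1}.
$$
By b), the source and the target of $\sigma_j$ have the same dimension. Fix $j\geqslant1$ and suppose that $\sigma_k$ is bijective for all $k>j$. We first prove the following claim.

\textit{Let $v_i:\IR\to U_y\cap N_i$ be polynomial maps with $v_i(0)=e$, linear modulo $[N_i,N_i]$, such that $v_1(t)\cdots v_m(t)\in U_y^{j+1}$. Then $v_i(t)\in M_i^{j+1}$ for all $i$.}

Indeed, suppose that the product lies in $U_y^k$ with $k>j$. The group $U_y^k/U_y^{k+1}$ is central in $U_y/U_y^{k+1}$, and $\sigma_k$ is bijective. So we can multiply each $v_i$ on the right by a polynomial map to $M_i^k$, equal to $e$ at $t=0$, in such a way that the product lies in $U_y^{k+1}$. Repeating this, we obtain polynomial maps $u_i(t)\in v_i(t)M_i^{j+1}$ with product $e$. By c), $u_i$ is linear modulo $[N_i,N_i]$ for all but at most two $i$. Proposition \ref{bend} gives $u_i=e$ for all $i$, which proves the claim.

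Now let $\xi_i\in\gm_i^j$ with $\sum_i\xi_i\in\gu_y^{j+1}$. The claim, applied to $v_i(t)=\exp(t\xi_i)$, shows that $\xi_i\in\gm_i^{j+1}$. So $\sigma_j$ is bijective. By descending induction all the $\sigma_j$ are bijective, and $\gu_y=\bigoplus_i\gm_i^1$.

Finally let $\xi\in\gu_y\cap\gn_a$, and write $-\xi=\sum_i\xi_i$ with $\xi_i\in\gm_i^1$. Apply the claim with $j=1$ to $v_a(t)=\exp(t(\xi+\xi_a))$ and $v_i(t)=\exp(t\xi_i)$ for $i\neq a$. It gives $\xi+\xi_a\in\gm_a^2$, so $\xi\in\gm_a^1$.
\end{proof}

\begin{pro}\label{levi}
A Levi-movable problem $\bfw$ is stiff. Suppose in addition that all but at most two of the $w_i$ are mild, and let $S$ be the set of pairs $(y,\bfF)$ with $\bfF$ positive and $y$ a real point of $\bigcap_iC_{w_i}(F_i)$. Then $S$ consists of transverse solutions, and it is closed in the product of $X(\IR)$ with the space of positive tuples.
\end{pro}
\begin{proof}
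For $y\in\bigcap_iC_{w_i}(F_i)$ put $\gm_i^j=\gu_y^j\cap\gn_i$. Condition a) of Lemma \ref{graded} is clear. The pair $(y,F_i)$ is conjugate to $(w_iP,B_-)$. For this pair, $\gm_i^j$ is the sum of the $\g_{w_i\beta}$ with $\beta\in\Phi(w_i)$ of level at least $j$. So b) is Levi-movability. If $w_i$ is mild, no $\g_{-\alpha}$ with $\alpha$ simple occurs in $\gm_i^2$, so $\gm_i^2\subset[\gn_i,\gn_i]$.

At a general point of $I$ the $\gm_i^1$ are independent. By b), $\gu_y^j=\bigoplus_i\gm_i^j$ for all $j$, so all the $\sigma_j$ are bijective. If $u_1\cdots u_m=e$ with all $u_i\in M_i^j$, the injectivity of $\sigma_j$ forces $u_i\in M_i^{j+1}$. Hence $\bfw$ is stiff.

Under the mildness hypothesis, Lemma \ref{graded} shows that the points of $S$ are transverse solutions. Let a sequence in $S$ converge to $(y,\bfF)$ with $\bfF$ positive. Along a subsequence, all the spaces $\gm_i^j$ converge. Conditions a), b) and c) are closed, so the limits satisfy them at $(y,\bfF)$. By Lemma \ref{graded}, $\dim(\gu_y\cap\gn_i)=l(w_i)$. Thus $y\in X_{w_i}(F_i)$ lies in an $F_i$-orbit of codimension $l(w_i)$, which must be $C_{w_i}(F_i)$.
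\end{proof}

\subsection{The number of real solutions}
For a monotone problem, let $r(\bfF)$ be the number of real solutions. For a problem satisfying the hypotheses of Proposition \ref{levi}, mildness included, let $r(\bfF)$ be the number of real solutions lying in the cells $C_{w_i}(F_i)$.

\begin{cor}\label{constant}
In both cases $r(\bfF)$ is the same for all positive tuples, and the solutions that it counts are transverse.
\end{cor}
\begin{proof}
The tuples (\ref{normal}) form a connected manifold. By Propositions \ref{monotone} and \ref{levi} and the implicit function theorem, the solutions in question map to it by a local homeomorphism. This map is proper, since they form a closed set and $X(\IR)$ is compact. So it is a finite covering.
\end{proof}

\section{Volume forms on Bott-Samelson cells}

The purpose of this section is to prove the following statement.

\begin{thm}\label{onepoint}
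Let $\bfw$ be a stiff and balanced Schubert problem. There is a positive tuple for which $\bfw$ has $c(\bfw)$ real solutions, all lying in the cells $C_{w_i}(F_i)$.
\end{thm}

A solution and two consecutive flags determine a point of a Bott-Samelson cell, modulo $N$. We show that these $m$ points give birational coordinates on the variety of solutions, and that the Schubert problem preserves the logarithmic volume form in these coordinates.

\subsection{Invariant forms}
The Chevalley basis determines, up to sign, an invariant top form $\omega_K$ on each of the groups $K=G$, $H$, $N$, $N_-$, and on each $H$-stable connected subgroup of $N$. Conjugation by the $\bar w$ respects these forms. If a subgroup of $N$ is parametrized as the product of its root subgroups, its form is $dz$.

Suppose that $K$ acts generically freely on a variety and preserves a rational top form $\omega$. We write $\omega/K$ for the form on the birational quotient obtained by contracting $\omega$ with the basis of $\gk$. In this way $\calA=G/N$ carries a $G$-invariant form $\omega_\calA$. The right action of $h\in H$ multiplies it by $h^{2\rho}$.

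Let $\Delta$ be the generalized minor \cite{FZ} defined by $\Delta(n\bar w_0hn')=h^\rho$ for $n,n'\in N$ and $h\in H$. It is nonzero exactly on $Bw_0B$, and\begin{equation}\label{weight}
\Delta(h^{-1}gh')=h^\rho h'^\rho\Delta(g),\qquad h,h'\in H.
\end{equation}
For $A=gN$ and $A'=g'N$ we put $\Delta(A,A')=\Delta(g^{-1}g')$.

\subsection{Logarithmic coordinates}
For a simple root $\alpha$ let $p_\alpha(z)=x_\alpha(z)\bar s_\alpha$. For a word $\bfi=(\alpha_1,\dots,\alpha_n)$, not necessarily reduced, let $g_\bfi(z)=p_{\alpha_1}(z_1)\cdots p_{\alpha_n}(z_n)$. The $z_k$ are the standard coordinates, as in \cite{Mo}, on the open Bott-Samelson cell
$$
\calO^\bfi=N\bar s_{\alpha_1}N\times_N\dots\times_NN\bar s_{\alpha_n}N/N.
$$
This is the space of galleries of flags of type $\bfi$ starting at $B$, and $N$ acts on it on the left.

If $b\in hN$ with $h\in H$, then $bp_\alpha(z)=p_\alpha(h^\alpha z+a)b'$, where $a$ depends only on $b$, and $b'\in\bar s_\alpha^{-1}h\bar s_\alpha N$. Let $x=s_{\alpha_1}\cdots s_{\alpha_n}$. Iterating, and using $\sum_ks_{\alpha_1}\cdots s_{\alpha_{k-1}}\alpha_k=\rho-x\rho$, one gets
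\begin{equation}\label{push}
b\,g_\bfi(z)=g_\bfi(z')\,b',\qquad b'\in h'N,\qquad h'^\rho=h^{x\rho},\qquad\det\frac{\partial z'}{\partial z}=h^{\rho-x\rho},
\end{equation}
where the Jacobian matrix is triangular.

The first lemma is known, see for instance \cite{La}.

\begin{lem}\label{lusztigform}
The parameters $t_k$ in (\ref{lusztig}) are birational coordinates on $N_-$, and $\omega_{N_-}/\Delta=\dlog t$.
\end{lem}
\begin{proof}
One has $x_{-\alpha}(t)=p_\alpha(t^{-1})\check\alpha(t)x_\alpha(t^{-1})$. Moving the factors in $B$ to the right, write the element $n$ in (\ref{lusztig}) as $g_\bfi(z)b$ with $b\in hN$. The change of variables from $t$ to $z$ is triangular and birational. Since $\check\alpha(t)^\rho=t$, (\ref{push}) gives
$$
h^\rho\,dz=\prod_k(t_k^{-2}\cdot t_k)\,dt=\dlog t.
$$
Comparing $\omega_\calA$ in the charts $N_-H$ and $N\bar w_0H$ gives $\omega_{N_-}=h^{2\rho}dz$. Finally, $\Delta(n)=h^\rho$.
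\end{proof}

The coordinates in the next lemma are of the same kind as those attached to positive subexpressions in \cite{D, Mo}. We construct them by the moves used in \cite{Me, CGGS}.

\begin{lem}\label{BS}
Suppose that $\Delta(g_\bfi(z))$ is not identically zero. Then $\calO^\bfi/N$ has birational coordinates $t$, defined over $\IQ$, such that
$$
\frac{dz/N}{\Delta(g_\bfi(z))}=\dlog t.
$$
\end{lem}
\begin{proof}
The Demazure product of $\bfi$ is $w_0$. So $\bfi$ can be brought to a reduced word for $w_0$ by braid moves and by moves $(\alpha,\alpha)\to(\alpha)$. For a reduced word, $N$ acts simply transitively, $dz=\omega_N$ and $\Delta(g_\bfi(z))=1$, so the statement holds. A braid move gives an $N$-equivariant isomorphism of cells, preserving $g_\bfi(z)$ and $dz$.

For the other move one uses the identity
$$
p_\alpha(a)p_\alpha(t)=p_\alpha(a-t^{-1})\,\check\alpha(t)x_\alpha(-t^{-1}),\qquad t\neq0,
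$$
and moves the factor in $B$ to the right through the remaining letters. This gives a birational map $z\mapsto(z',t)$ from $\calO^\bfi$ to $\calO^{\bfi'}\times\IC^*$, where $\bfi'$ is the shorter word. The first component deletes one flag from the gallery, so it is $N$-equivariant. The function $t$ is determined by the double coset $Np_\alpha(a)p_\alpha(t)N$, so it is $N$-invariant. Let $h=\check\alpha(t)$ and let $x$ be the product of the remaining letters. By (\ref{push}),
$$
dz'\wedge dt=h^{\rho-x\rho}\,dz,\qquad\Delta(g_\bfi(z))=h^{x\rho}\,\Delta(g_{\bfi'}(z')).
$$
Hence $dz/\Delta(g_\bfi(z))=dz'/\Delta(g_{\bfi'}(z'))\wedge dt/t$, and one concludes by induction.
\end{proof}

For $v\in W$ let $K_v=N\cap\bar vN\bar v^{-1}$.

\begin{cor}\label{edge}
Let $v,v'\in W$ be such that $\Delta(\bar v^{-1}r\bar v')$ is not identically zero for $r\in N$. Then $K_v\times K_{v'}$ acts generically freely on $N$ by left and right multiplication, and $K_v\backslash N/K_{v'}$ has birational coordinates $t$, defined over $\IQ$, such that
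$$
\frac{\omega_N/(K_v\times K_{v'})}{\Delta(\bar v^{-1}r\bar v')}=\dlog t.
$$
\end{cor}
\begin{proof}
The action is free wherever $\bar v\cdot B$ and $r\bar v'\cdot B$ are opposite. The map $(n,r)\mapsto[n\bar v^{-1},r\bar v']$ identifies $N\bar v^{-1}N\times_NN\bar v'N/N$ with the quotient of $N\times N$ by the action
$$
(k,k')\cdot(n,r)=(n\bar v^{-1}k^{-1}\bar v,\;krk'^{-1}),\qquad k\in K_v,\;k'\in K_{v'}.
$$
Let $\bfi$ be a reduced word for $v^{-1}$ followed by one for $v'$. The elements $\bar v^{-1}$ and $\overline{v^{-1}}$ differ by an element of $H$ of order at most $2$, which affects only signs. So this quotient is $\calO^\bfi$. Computing on the slice $(N\cap\bar v^{-1}N_-\bar v)\times(N\cap\bar v'N_-\bar v'^{-1})$, one sees that its form is $dz$. Now divide by $N$ on the left and apply Lemma \ref{BS}.
\end{proof}

\subsection{The Jacobian of a Schubert problem}
Let $\bfw$ be stiff and balanced. We first reduce to the case $P=B$. Let $w_P$ be the longest element of $W_P$, and consider the problem $(w_1w_P,w_2,\dots,w_m)$ on $G/B$. Its first cell maps isomorphically to $C_{w_1}(F_1)$, and its other conditions are pulled back from $X$. So for a general tuple, its solutions project bijectively to those of $\bfw$. It is balanced, because $\Phi(w_1w_P)$ consists of $w_P\Phi(w_1)$ and the positive roots of the Levi subgroup. In a relation $u_1\cdots u_m=e$ for the new problem, $u_2,\dots,u_m$ lie in $U_y$, and hence so does $u_1$. Thus the new problem is stiff as well.

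So let $P=B$. Put $v_i=w_i^{-1}w_0$ and $K_i=K_{v_i}$. The roots of $\gk_i$ form the set $\Phi(w_i)$. The base point of $G/B$ lies in $C_{w_i}(F)$ exactly when $F=n_i\bar v_i\cdot B$ for some $n_i\in N$. Let $Y=\prod_iN/K_i$, with its invariant form $\omega_Y$, and define
$$
\phi:\;(G\times_NY)\times H^{m-1}\to\calA^m,\qquad([g,(n_iK_i)_i],h_2,\dots,h_m)\mapsto(gn_i\bar v_ih_iN)_i,
$$
where $h_1=e$. By the Bruhat decomposition, taking $gB$ identifies a fiber of $\phi$ with the set of solutions lying in the cells, for the underlying tuple of flags. Dividing by $G$, we obtain a rational map of degree $c(\bfw)$, defined over $\IQ$,
$$
\bar\phi:\;Y/N\times H^{m-1}\dashrightarrow\calA^m/G.
$$

A general point of $\calA^m/G$ has a unique representative with
$$
A_m=\bar w_0N,\qquad A_j=a_2\cdots a_jb_jN\quad(1\leqslant j<m),\qquad a_j\in N_-,\;b_j\in H.
$$
Let $x$ consist of the parameters (\ref{lusztig}) of the $a_j$ and the values of the fundamental weights on the $b_j$. These are birational coordinates, and their positive values give positive tuples. One has $\omega_\calA^m/G=\bigwedge_j\omega_{N_-}(a_j)\wedge\bigwedge_jb_j^{2\rho}\omega_H(b_j)$. So (\ref{weight}) and Lemma \ref{lusztigform} give
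\begin{equation}\label{confform}
\frac{\omega_\calA^m/G}{\prod_{i=1}^m\Delta(A_i,A_{i+1})}=\dlog x.
\end{equation}

\begin{pro}\label{jacobian}
The variety $Y/N\times H^{m-1}$ has birational coordinates $\tau$, defined over $\IQ$, such that $\bar\phi^*\dlog x=\dlog\tau$.
\end{pro}
\begin{proof}
\textbf{The Jacobian of $\phi$}: We compute at $g=e$. Translating on the left by $n_i^{-1}$ and on the right by $h_i^{-1}$ identifies the $i$-th tangent space of the target with $\g/\Ad(\bar v_i)\gn$. The right translation contributes a factor $h_i^{2\rho}$. The tangent directions of $Y\times H^{m-1}$, together with the subspace $\gh$ of the Lie algebra of $G$, map onto $\bigoplus_i\gb/\gk_i$ with determinant $\pm1$. The induced map on the quotients is
$$
\g/\gb\to\bigoplus_i\g/(\gb+\Ad(\bar v_i)\gn),\qquad Z\mapsto(\Ad(n_i^{-1})Z)_i.
$$
Let $D$ be its determinant in the Chevalley bases. Then $D\not\equiv0$, since $\phi$ is dominant. Put $r_i=n_i^{-1}n_{i+1}$. By (\ref{weight}) and (\ref{confform}), the factors $h_i^{2\rho}$ cancel and
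\begin{equation}\label{first}
\bar\phi^*\dlog x=\frac{D\cdot\omega_Y/N}{\prod_i\Delta(\bar v_i^{-1}r_i\bar v_{i+1})}\wedge\omega_H^{m-1}.
\end{equation}

\noindent\textbf{The map to the double quotients}: Consider
$$
\psi:\;Y/N\dashrightarrow\prod_iK_i\backslash N/K_{i+1},\qquad(n_iK_i)_i\mapsto(K_ir_iK_{i+1})_i.
$$
Corollary \ref{edge} applies to each factor, since $\phi$ is dominant. Let $K=\prod_iK_i$, and let $K\times K$ act on $N^m$ by $(k,k')\cdot r=(k_ir_ik'^{-1}_{i+1})_i$. Let $\pi:N^m\to N$ be the product map and $\Sigma=\pi^{-1}(e)$. Then $Y/N$ is the quotient of $\Sigma$ by the diagonal copy of $K$, and $\psi$ is induced by the inclusion $\Sigma\subset N^m$. The form $\omega_N^m$ is the product of $\pi^*\omega_N$ and the invariant form of $\Sigma\cong N^{m-1}$. Contract it first with the basis of $\gk\oplus0$, which has $\dim N$ elements, and then with that of the diagonal. This gives
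\begin{equation}\label{second}
\psi^*\bigl(\omega_N^m/(K\times K)\bigr)=D'\cdot\omega_Y/N,
\end{equation}
where $D'$ is the Jacobian at $e$ of the map $K\to N$, $k\mapsto k_1r_1\cdots k_mr_m$. Since $r_1\cdots r_{i-1}=n_1^{-1}n_i$, it is the determinant of
$$
\bigoplus_i\gk_i\to\gn,\qquad(\xi_i)_i\mapsto\sum_i\Ad(n_i)\xi_i.
$$

\noindent\textbf{Comparison}: With respect to the invariant form, this last map is the transpose of the one defining $D$. Let $\lambda_\beta$ be the value of the form on $(e_\beta,e_{-\beta})$. Then
$$
D'\prod_{\beta>0}\lambda_\beta=\pm D\prod_i\prod_{\beta\in\Phi(w_i)}\lambda_\beta.
$$
As $\bfw$ is balanced, $D'=\pm D$. In particular $\psi$ is dominant.

Let $r\in\Sigma$ be general, and suppose that $r'\in\Sigma$ lies in its $K\times K$-orbit. Modulo the diagonal, one has $r'=(k_ir_i)_i$ with $k\in K$, and then $\prod_in_ik_in_i^{-1}=e$. By stiffness $k=e$. So $\psi$ is birational.

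Let $\tau$ consist of the pullbacks by $\psi$ of the coordinates in Corollary \ref{edge}, together with the values of the fundamental weights on $h_2,\dots,h_m$. The result follows from (\ref{first}) and (\ref{second}).
\end{proof}

\subsection{Real solutions}
The next lemma rests on the familiar fact that the logarithmic volume form of a torus singles out its monomial valuations, see \cite{GHK}.

\begin{lem}\label{hahn}
Let $\IR(x_1,\dots,x_M)\subset\IR(\tau_1,\dots,\tau_M)$ be an extension of degree $c$ of rational function fields, with $\dlog x=\pm\dlog\tau$. Then the points $x\in\IR_{>0}^M$ having $c$ distinct real preimages form a Zariski dense set.
\end{lem}
\begin{proof}
Order $\Gamma=\IQ^M$ lexicographically. The field of Hahn series $\mathbf{R}=\IR((\epsilon^\Gamma))$ is real closed, with algebraic closure $\mathbf{C}=\IC((\epsilon^\Gamma))$. Send $x_j$ to $\epsilon^{\gamma}$, where $\gamma$ is the $j$-th standard basis vector. These elements are positive and algebraically independent over $\IR$. The embedding extends in $c$ ways to $\IR(\tau)\to\mathbf{C}$. By Tarski's transfer principle, it is enough to show that each extension takes values in $\mathbf{R}$.

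Fix an extension and write $\tau_k=a_k\epsilon^{\gamma_k}(1+\cdots)$, with $a_k\in\IC^*$, where the dots stand for terms of positive valuation. The derivations $x_j\partial/\partial x_j$ extend termwise to $\mathbf{C}$, and this agrees with their unique extensions to $\IR(\tau)$. So
$$
\pm1=\det\Bigl(\frac{x_j}{\tau_k}\frac{\partial\tau_k}{\partial x_j}\Bigr)=\det(\gamma_1,\dots,\gamma_M)+\cdots,
$$
and $\det(\gamma_1,\dots,\gamma_M)=\pm1$. In particular, distinct monomials in $\tau$ have distinct valuations. As $x_j$ is a real rational function of $\tau$, it follows that
\begin{equation}\label{leading}
x_j=b_j\,\tau^{\delta_j}\,\frac{1+f_j(\tau)}{1+g_j(\tau)},\qquad b_j\in\IR^*,\quad\delta_j\in\IZ^M,
\end{equation}
where $f_j$ and $g_j$ are real Laurent polynomials whose monomials all have positive valuation. The matrix $\delta$ with rows $\delta_j$ is inverse to the matrix with rows $\gamma_k$, so $\delta\in GL_M(\IZ)$. The leading coefficients satisfy $b_ja^{\delta_j}=1$. Hence each $a_k$ is a Laurent monomial in the $b_j$, and is real.

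Conjugating coefficients gives another preimage $\bar\tau$ of $x$, and we have shown that $\bar\tau_k=\tau_k(1+\eta_k)$ with $\eta_k$ of positive valuation. Suppose that the $\eta_k$ are not all zero, and let $\mu$ be their least valuation. Dividing (\ref{leading}) for $\bar\tau$ by (\ref{leading}) for $\tau$ shows that $\sum_k\delta_{jk}\eta_k$ has valuation greater than $\mu$ for all $j$. This contradicts the invertibility of $\delta$. So $\bar\tau=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onepoint}]
For $x$ outside a hypersurface, the preimages of $x$ under $\bar\phi$ correspond bijectively to the $c(\bfw)$ solutions, compatibly with complex conjugation, and these solutions lie in the cells. By Proposition \ref{jacobian} and Lemma \ref{hahn}, there is such an $x$ with positive coordinates and only real preimages.
\end{proof}

\section{Proofs of the main theorems}

We now combine Sections 3 and 4, and treat the unbalanced problems. We end by explaining how the conjectures in type $A$ are recovered.

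\subsection{Balanced problems}

\begin{proof}[Proof of Theorem \ref{mainA}, part 1), and of Theorem \ref{mainC}]
The problem $\bfw$ is stiff, by Proposition \ref{monotone} or \ref{levi}. By Theorem \ref{onepoint}, $r(\bfF)=c(\bfw)$ for one positive tuple. By Corollary \ref{constant}, every positive tuple has $c(\bfw)$ real transverse solutions. By Lemma \ref{exhaust} there is no other solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{minuscule}]
In types $A$, $D$ and $E$, minuscule varieties are cominuscule, and Theorem \ref{mainA} applies. The remaining ones are $B_n/P_n\cong D_{n+1}/P_{n+1}$ and $C_n/P_1\cong A_{2n-1}/P_1$. In each case the two groups define the same Schubert varieties. Under the folding embedding, each $x_{-\alpha}(t)$ becomes a product of commuting elements $x_{-\alpha'}(t)$, and a reduced word for $w_0$ becomes a reduced word for $w_0$. So positive tuples go to positive tuples, and the result follows from the simply laced case.
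\end{proof}

\subsection{Unbalanced problems}

\begin{proof}[Proof of Theorem \ref{mainA}, part 2)]
An unbalanced monotone problem lives on a Lagrangian Grassmannian or on an odd-dimensional quadric. Suppose that $y$ is a real solution. By Proposition \ref{monotone}, it is transverse and lies in the cells.

\noindent\textbf{Case $X=LG(n,2n)$}: Let $L_i$ be the Lagrangian subspace of the flag $F_i$. Then $d_i=\dim(y\cap L_i)$ is the number of long roots in $\Phi(w_i)$, and $\triangle(\gu)$ has $n$ long roots. We show that $\sum_id_i=n$, which contradicts the assumption that $\bfw$ is unbalanced.

If $\varepsilon_a+\varepsilon_b\in\Phi(w_i)$, then $2\varepsilon_a$ or $2\varepsilon_b$ lies in $\Phi(w_i)$. So, under the identification $\gu_y=\mathrm{Sym}^2y$, the $i$-th conormal space is contained in $(y\cap L_i)\cdot y$. By transversality the subspaces $y\cap L_i$ span $y$, and $\sum_id_i\geqslant n$.

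The flags $F_{m+1}$ which extend $\bfF$ to a positive tuple form a non-empty open set. Choose one with $y\cap L_{m+1}=0$, and put the extended tuple in the form (\ref{normal}). Lagrangians transverse to $L_{m+1}$ are graphs of symmetric matrices. On these, $x_{-\alpha}(t)$ acts by congruence if $\alpha$ is short. If $\alpha$ is long, it adds $t$ times a fixed matrix of rank one, which we may take to be positive semidefinite. So $n_j\in N_-^{>0}$ acts by $S\mapsto gSg^T+S_0$ with $S_0\geqslant0$. Moreover $S_0$ is invertible, because $n_j\cdot B$ is opposite to $B$. Hence the matrices of the $L_i$ satisfy $S_1<\dots<S_m$. Let $S$ be the matrix of $y$. Then $S_i-S$ has nullity $d_i$, and $S_{i+1}-S$ has at least $d_i$ more positive eigenvalues than $S_i-S$. Thus $\sum_id_i\leqslant n$.

\noindent\textbf{Case $X=Q^{2n-1}$}: There is one short root in $\triangle(\gu)$, and it belongs to $\Phi(w)$ exactly when $l(w)\geqslant n$. So $\bfw$ is unbalanced exactly when $l(w_i)\leqslant n-1$ for all $i$. Let $F(z)=\exp(zf)\cdot B$ and $F(\infty)=B_-$. By (P1), these flags form a positive tuple for any increasing sequence of values of $z$. By Corollary \ref{constant}, we may assume that $F_i=F(z_i)$ with $z_i\in\IR$.

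Let $v\in\IR^{2n+1}$ be a highest weight vector. The isotropic subspaces of $F(z)$ are the osculating spaces of the curve $\exp(zf)v$. Pairing this curve with a vector spanning $y$ gives a nonzero real polynomial of degree at most $2n$. It vanishes to order exactly $l(w_i)$ at $z_i$, which accounts for $2n-1$ roots. So it has one more root $z_0\in\IR\cup\{\infty\}$, different from the $z_i$, and $y$ lies on the Schubert divisor of $F(z_0)$. The total codimension of the conditions on $y$ is now $2n>\dim X$, contradicting Theorem \ref{mainB}.
\end{proof}

\subsection{Relation to the conjectures in type $A$}
Let $G=SL(n,\IC)$. Every simple root is cominuscule, so monotone problems are defined on all partial flag varieties. For Grassmannians, Theorem \ref{mainA} is the total positivity conjecture \cite[Conjecture 4.1]{S1}. Flags osculating the rational normal curve at real points, taken in their cyclic order, form a positive tuple by (P1). So one obtains a new proof of the theorem of Mukhin, Tarasov and Varchenko, as well as the monotone conjecture of \cite{RSSS}.

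Finally, consider flags secant to the curve along disjoint real intervals, again in cyclic order. Contract the points defining each flag to a single point of its interval, using derivatives when points collide. Any $n$ points of the curve, counted with multiplicity, span $\IR^n$. So the flags stay pairwise opposite during this deformation, and by Lemma \ref{openclosed} the original tuple is positive. Thus Theorem \ref{mainA} also gives the secant conjecture \cite{GHH}, for conditions of any codimension, and the monotone secant conjecture \cite{HHM}.

\begin{thebibliography}{99}

\bibitem{ALS} N. Arkani-Hamed, T. Lam and M. Spradlin, \textit{Non-perturbative geometries for planar $\mathcal{N}=4$ SYM amplitudes}, J. High Energy Phys. (2021), no. 3, 65.

\bibitem{BK} P. Belkale and S. Kumar, \textit{Eigenvalue problem and a new product in cohomology of flag varieties}, Invent. Math. 166 (2006), 185--228.

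\bibitem{CGGS} R. Casals, E. Gorsky, M. Gorsky and J. Simental, \textit{Algebraic weaves and braid varieties}, arXiv:2012.06931.

\bibitem{D} V. Deodhar, \textit{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985), 499--511.

\bibitem{EG} A. Eremenko and A. Gabrielov, \textit{Rational functions with real critical points and the B. and M. Shapiro conjecture in real enumerative geometry}, Ann. of Math. 155 (2002), 105--129.

\bibitem{EGSV} A. Eremenko, A. Gabrielov, M. Shapiro and A. Vainshtein, \textit{Rational functions and real Schubert calculus}, Proc. Amer. Math. Soc. 134 (2006), 949--957.

\bibitem{FTWZ} X. Flamm, N. Tholozan, T. Wang and T. Zhang, \textit{Positive representations over real closed fields}, arXiv:2601.05102.

\bibitem{FG} V. Fock and A. Goncharov, \textit{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006), 1--211.

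\bibitem{FZ} S. Fomin and A. Zelevinsky, \textit{Double Bruhat cells and total positivity}, J. Amer. Math. Soc. 12 (1999), 335--380.

\bibitem{GHH} L. Garc\'ia-Puente, N. Hein, C. Hillar, A. Mart\'in del Campo, J. Ruffo, F. Sottile and Z. Teitler, \textit{The secant conjecture in the real Schubert calculus}, Exp. Math. 21 (2012), 252--265.

\bibitem{GHK} M. Gross, P. Hacking and S. Keel, \textit{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015), 137--175.

\bibitem{HHM} N. Hein, C. Hillar, A. Mart\'in del Campo, F. Sottile and Z. Teitler, \textit{The monotone secant conjecture in the real Schubert calculus}, Exp. Math. 24 (2015), 261--269.

\bibitem{K} S. Karp, \textit{Wronskians, total positivity, and real Schubert calculus}, arXiv:2110.02301.

\bibitem{KP} S. Karp and K. Purbhoo, \textit{Universal Pl\"ucker coordinates for the Wronski map and positivity in real Schubert calculus}, arXiv:2309.04645.

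\bibitem{Kl} S. Kleiman, \textit{The transversality of a general translate}, Compositio Math. 28 (1974), 287--297.

\bibitem{La} T. Lam, \textit{Whittaker functions, geometric crystals, and quantum Schubert calculus}, arXiv:1308.5451.

\bibitem{Lu} G. Lusztig, \textit{Total positivity in reductive groups}, in: Lie theory and geometry, Progr. Math. 123, Birkh\"auser, 1994, 531--568.

\bibitem{Me} A. Mellit, \textit{Cell decompositions of character varieties}, arXiv:1905.10685.

\bibitem{Mo} V. Mouquin, \textit{Cell decompositions of double Bott-Samelson varieties}, arXiv preprint, October 2013.

\bibitem{MTV1} E. Mukhin, V. Tarasov and A. Varchenko, \textit{The B. and M. Shapiro conjecture in real algebraic geometry and the Bethe ansatz}, Ann. of Math. 170 (2009), 863--881.

\bibitem{MTV2} E. Mukhin, V. Tarasov and A. Varchenko, \textit{Schubert calculus and representations of the general linear group}, J. Amer. Math. Soc. 22 (2009), 909--940.

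\bibitem{P} K. Purbhoo, \textit{Reality and transversality for Schubert calculus in $OG(n,2n+1)$}, arXiv:0911.2039.

\bibitem{RSSS} J. Ruffo, Y. Sivan, E. Soprunova and F. Sottile, \textit{Experimentation and conjectures in the real Schubert calculus for flag manifolds}, Exp. Math. 15 (2006), 199--221.

\bibitem{SSS} N. Saldanha, B. Shapiro and M. Shapiro, \textit{Grassmann convexity and multiplicative Sturm theory, revisited}, Mosc. Math. J. 21 (2021), 613--637.

\bibitem{SS} B. Shapiro and M. Shapiro, \textit{Projective convexity in $\mathbb{P}^3$ implies Grassmann convexity}, Internat. J. Math. 11 (2000), 579--588.

\bibitem{S1} F. Sottile, \textit{Real Schubert calculus: polynomial systems and a conjecture of Shapiro and Shapiro}, Exp. Math. 9 (2000), 161--182.

\bibitem{S2} F. Sottile, \textit{Some real and unreal enumerative geometry for flag manifolds}, Michigan Math. J. 48 (2000), 573--592.

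\bibitem{S3} F. Sottile, \textit{Frontiers of reality in Schubert calculus}, Bull. Amer. Math. Soc. 47 (2010), 31--71.

\bibitem{V} R. Vakil, \textit{Schubert induction}, Ann. of Math. 164 (2006), 489--512.

\bibitem{WY} B. Webster and M. Yakimov, \textit{A Deodhar-type stratification on the double flag variety}, Transform. Groups 12 (2007), 769--785.

\end{thebibliography}

\end{document}
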